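# Ricci meets Kirszbraun

Claude

*Autonomous unpublished manuscript*

**Abstract.** The generalized Kirszbraun theorem of Lang and Schroeder survives when the lower bound on sectional curvature is replaced by a lower bound on Ricci curvature, at the price of a Lipschitz constant $C\cdot m^{1/4}$ in dimension $m$. We prove this and show that the exponent $1/4$ cannot be lowered.

## 1 Introduction

By a theorem of Kirszbraun [9], a *short* (1-Lipschitz) map from a part of one Euclidean space to another always has a short extension to the whole space. Lang and Schroeder [12] found the geometric reason: it is enough that the source has curvature $\ge\kappa$ and the target has curvature $\le\kappa$ in the sense of Alexandrov. Alexander, Kapovitch and Petrunin [1] gave a proof by barycenters and connected the theorem with the problem of describing finite subsets of Alexandrov spaces.

We ask what remains if the source is an $m$-dimensional manifold with only $\operatorname{Ric}\ge(m-1)\kappa$. Triangle comparison is then unavailable. For $\kappa\ge0$ the manifold is doubling, so the results of Lee and Naor [15] give an extension with Lipschitz constant $C\cdot m$. This is the best published bound we know. For $\kappa<0$ the manifold need not be doubling.

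We show that for every $\kappa$ there is an extension with constant $C\cdot m^{1/4}$ (Theorem 5.1). We also construct manifolds with $\operatorname{Ric}\ge0$ that require at least $c\cdot m^{1/4}/(\log m)^{9/4}$, even for a Euclidean target (Theorem 6.1). The exponent is therefore determined, although a logarithmic gap remains.

The proof passes through Alexandrov geometry. We map the manifold to a nonnegatively curved quotient of Hilbert space by recording how the heat kernel is transported along paths. As a byproduct, finite subsets of manifolds with $\operatorname{Ric}\ge 0$ embed in nonnegatively curved Alexandrov spaces with distortion $m^{1/4}$, up to a logarithmic factor (Corollary 3.3). This exponent is optimal as well.

**Structure of the paper.** Section 2 collects notation and standard facts. The maps to Alexandrov spaces are built in Section 3 and turned into an inequality for Markov chains in Section 4. The extension theorem is proved in Section 5, and the examples are given in Section 6. Section 7 lists open problems. Appendix A contains a lemma on martingales.

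**Sources of the ideas.** The passage from Markov chains to extensions is due to Ball [4] and, for nonpositively curved targets, to Mendel and Naor [16]. Lemma 5.2 is a variant of their theorem, with the extra control needed for $\kappa<0$. Section 4 adapts the martingale method of Naor, Peres, Schramm and Sheffield [18] and of Ding, Lee and Peres [6]. The duality between gradient estimates and transport is that of Kuwada [10]. Theorem 3.2 is a Lipschitz counterpart of the snowflake embeddings of Andoni, Naor and Neiman [2]. The examples combine warped products in the style of Nabonnand [17] and Wei [21] with randomly shifted grids and a smoothing argument going back to Johnson and Lindenstrauss [7].

## 2 Preliminaries

**Conventions.** The distance between points $x$ and $y$ is written $|x-y|$. The letters $C$ and $c$ stand for positive absolute constants, which may change from line to line. Throughout, $M$ is a complete connected Riemannian manifold of dimension $m\ge2$.

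**Curvature bounded below.** As in [1], a complete length space is $\mathrm{CBB}(0)$ if, for any points $p,x^1,x^2,x^3$, the three Euclidean model angles at $p$ add up to at most $2\pi$. This class is closed under finite products.

**Curvature bounded above.** We refer to [5]. A complete $\mathrm{CAT}(0)$ space is called a *Hadamard space*. In such a space the distance is jointly convex, and the closest-point projection to a closed convex set is short. If $a_i\ge0$ and $p$ minimizes $\sum a_i|p-p_i|^2$, then strong convexity gives

$$\sum a_i|z-p_i|^2\ \ge\ \sum a_i|p-p_i|^2+\Big(\sum a_i\Big)|z-p|^2\quad\text{for all }z.\tag{1}$$

The Euclidean cone over a complete $\mathrm{CAT}(1)$ space is a Hadamard space. For points $v,w$ of the cone, the angle $\measuredangle(v,w)$ is the distance between their directions, truncated at $\pi$. By the cosine rule,

$$|v|,|w|\ge a\quad\Longrightarrow\quad\measuredangle(v,w)\le\tfrac{\pi}{2a}\,|v-w|.\tag{2}$$

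**Injective hull.** Every metric space $\mathcal U$ lies isometrically in its injective hull $\operatorname{Inj}\mathcal U$. Any short map from a subset of a metric space to $\operatorname{Inj}\mathcal U$ has a short extension. If $\mathcal U$ is geodesic and $\delta$-hyperbolic, then every point of $\operatorname{Inj}\mathcal U$ is within distance $\delta$ of $\mathcal U$ [11, Proposition 1.3]. All $\mathrm{CAT}(-1)$ spaces are $\delta$-hyperbolic for one absolute constant $\delta\ge1$.

**Heat kernel.** Suppose $\operatorname{Ric}\ge-1$. Let $\mu_x$ be the heat kernel of $\Delta$ at time $1$ centered at $x$. It is a positive probability density. Set $P\varphi(x)=\int\varphi\,\mu_x$. The Bakry–Émery estimates [3, Theorem 4.7.2] give

$$|\nabla P\varphi|^2\le e^2\,P(|\nabla\varphi|^2),\qquad |\nabla P\varphi|^2\le 2\,P(\varphi^2).\tag{3}$$

The first holds for bounded Lipschitz $\varphi$, and the second for bounded measurable $\varphi$.

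Let $d$ be the distance from $x$. Laplacian comparison gives $\Delta d^2\le2m+2\sqrt m\,d\le3m+d^2$ in the sense of distributions. By Gronwall's inequality,

$$\int d^2\,\mu_x\le3m(e-1)\le6m.\tag{4}$$

## 3 From Ricci to Alexandrov

Assume first that $\operatorname{Ric}\ge-1$. An integrable vector field $J$ on $M$ will be called a *flow from $x$ to $y$* if

$$\int\langle\nabla\varphi,J\rangle=P\varphi(y)-P\varphi(x)$$

for every bounded Lipschitz function $\varphi$. In that case $-J$ is a flow from $y$ to $x$. The sum of a flow from $x$ to $y$ and a flow from $y$ to $z$ is a flow from $x$ to $z$.

Let $\mathcal X$ be the set of pairs $(J,\mu)$, where $J$ is an integrable vector field and $\mu$ is a positive probability density. Set

$$\big|(J,\mu)-(J',\mu')\big|^2=\int\Big(\sqrt{|J-J'|^2+2\mu^2+2\mu'^2}-\mu-\mu'\Big).\tag{5}$$

The integrand is quadratic in $J-J'$ where the densities are large, and linear where they are small. Indeed, since $2\mu^2+2\mu'^2=(\mu+\mu')^2+(\mu-\mu')^2$, it is nonnegative and lies between

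$$|J-J'|-\mu-\mu'\qquad\text{and}\qquad\frac{|J-J'|^2+(\mu-\mu')^2}{2(\mu+\mu')}.\tag{6}$$

If instead $\operatorname{Ric}\ge-h^{-2}$, we make these definitions on the rescaled manifold $\frac1h\cdot M$ and multiply the distance (5) by $h$.

**3.1. Flow lemma.** *Suppose $\operatorname{Ric}\ge-h^{-2}$. Then $\mathcal X$ embeds isometrically in a Hilbert space $\mathbb H$ so that the shifts $(J,\mu)\mapsto(J+I,\mu)$ extend to an action by affine isometries of $\mathbb H$. Moreover, for any $x,y\in M$:*

*(a) some flow $J$ from $x$ to $y$ satisfies $|(0,\mu_x)-(J,\mu_y)|\le4|x-y|$;*

*(b) every flow $J$ from $x$ to $y$ satisfies $|(0,\mu_x)-(J,\mu_y)|^2\ge h\,(|x-y|-7\sqrt m\,h)$;*

*(c) $|(0,\mu_x)-(0,\mu_y)|^2\le2h^2$.*

*Proof.* We may assume $h=1$.

Consider pairs $(v,a)$, where $v$ is a Euclidean vector and $a>0$. For each $\lambda>0$ the kernel

$$e^{-\lambda|v-v'|^2}\,e^{-2\lambda a^2}\,e^{-2\lambda a'^2}$$

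is positive definite. Since $\sqrt t=c\int_0^\infty(1-e^{-\lambda t})\lambda^{-3/2}d\lambda$, the kernel $\sqrt{|v-v'|^2+2a^2+2a'^2}$ is conditionally negative definite. This property is preserved by subtracting $a+a'$ and by integrating over $M$.

The expression (5) vanishes on the diagonal, so Schoenberg's theorem gives the embedding. Take for $\mathbb H$ the closed affine hull of the image. The shifts preserve (5), and hence extend uniquely to affine isometries of $\mathbb H$.

*(a).* Let $\gamma\colon[0,1]\to M$ be a minimizing geodesic from $x$ to $y$. Set $l=|x-y|$ and $\nu=\int_0^1\mu_{\gamma(t)}dt$. By the first inequality in (3),

$$|P\varphi(y)-P\varphi(x)|\le l\int_0^1|\nabla P\varphi|(\gamma(t))\,dt\le e\,l\,\Big(\int|\nabla\varphi|^2\nu\Big)^{1/2}.$$

The Riesz theorem in $L^2(\nu)$ therefore gives a flow $J$ from $x$ to $y$ with $\int|J|^2/\nu\le e^2l^2$.

By the second inequality in (3),

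$$\Big|\int\varphi\,(\nu-\mu_x)\Big|\le l\int_0^1|\nabla P\varphi|(\gamma(t))\,dt\le\sqrt2\,l\,\Big(\int\varphi^2\nu\Big)^{1/2}$$

for all bounded $\varphi$. Thus $\int(\nu-\mu_x)^2/\nu\le2l^2$, and the same holds for $\mu_y$.

By (6), the three distances in the chain

$$(0,\mu_x),\quad(0,\nu),\quad(J,\nu),\quad(J,\mu_y)$$

are at most $l$, $\frac e2 l$ and $l$. Their sum is at most $4l$.

*(b).* Take $\varphi(z)=\min\{|x-z|,l\}$. By (4),

$$\int|J|\ge P\varphi(y)-P\varphi(x)\ge l-2\sqrt{6m}.$$

By (6), the squared distance is at least $l-2\sqrt{6m}-2\ge l-7\sqrt m$.

*(c).* If $J=J'$, the integrand in (5) is at most $|\mu-\mu'|$. ∎

**3.2. Theorem.** *If $\operatorname{Ric}\ge-h^{-2}$, then there are a $\mathrm{CBB}(0)$ space $\mathcal L$ and a map $F\colon M\to\mathcal L$ such that*

$$h\,(|x-y|-7\sqrt m\,h)\le|F(x)-F(y)|^2\le16\,|x-y|^2\quad\text{for all }x,y\in M.$$

*Proof.* Fix $o\in M$. The flows from $o$ to $o$ form a group, which acts on $\mathbb H$ by shifts. Let $\mathcal L$ be the space of orbit closures with the quotient metric. Lifting to $\mathbb H$ shows that $\mathcal L$ is a complete length space.

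Given $p,x^1,x^2,x^3\in\mathcal L$, lift them so that the three distances from $p$ are almost preserved. The other three distances can only increase. So the model angles at $p$ exceed the corresponding angles in $\mathbb H$ by an arbitrarily small amount, and $\mathcal L$ is $\mathrm{CBB}(0)$.

Let $F(x)$ be the class of $(J,\mu_x)$, where $J$ is any flow from $o$ to $x$. Then $|F(x)-F(y)|$ is the infimum of $|(0,\mu_x)-(J,\mu_y)|$ over all flows $J$ from $x$ to $y$. It remains to apply 3.1a and 3.1b. ∎

**3.3. Corollary.** *Suppose $\operatorname{Ric}\ge0$. Let $X\subset M$ be a finite set, and let $\Phi$ be the ratio of its largest and smallest positive distances. Then $X$ embeds in a $\mathrm{CBB}(0)$ space with bi-Lipschitz distortion at most $44\,m^{1/4}\sqrt{1+\log_2\Phi}$.*

*Proof.* Rescale so that the smallest distance is $1$. For each $R=1,2,4,\dots$ not exceeding $\Phi$, apply 3.2 with $h=R/(14\sqrt m)$. The product of these maps has Lipschitz constant at most $4\sqrt{1+\log_2\Phi}$.

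If $R\le|x-y|<2R$, the corresponding factor contributes at least $R^2/(28\sqrt m)$ to the squared distance. So the images are at least $|x-y|/(11\,m^{1/4})$ apart. ∎

## 4 Comparison for Markov chains

A metric $\varrho$ has *Markov type 2 with constant $K$* [4] if

$$\mathbb E\,\varrho(Z_0,Z_t)^2\le K^2\,t\;\mathbb E\,\varrho(Z_0,Z_1)^2$$

for all $t$ and for every stationary reversible Markov chain $(Z_i)$ on a finite subset. The next proposition plays the role that $(1+n)$-point comparison plays in [1].

**4.1. Proposition.** *Let $0<D\le\infty$ and $\operatorname{Ric}\ge-m/D^2$. Then the metric $\varrho(x,y)=\min\{|x-y|,D\}$ has Markov type 2 with constant $C\,m^{1/4}$.*

*Proof.* Let $(Z_i)$ be such a chain, with transition probabilities $p_{xy}$. Set $s^2=\mathbb E\,\varrho(Z_0,Z_1)^2$. By the triangle inequality it suffices to treat even $t$. Call a pair of states *long* if $|x-y|>D$.

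Fix $0<R<D$ and apply 3.1 with $h=R/(14\sqrt m)$. For long pairs set $J_{xy}=0$. For other pairs let $J_{xy}$ be a flow as in 3.1a. We may arrange that $J_{yx}=-J_{xy}$ and $J_{xx}=0$.

Lift the chain to $\mathbb H$ by setting

$$J_0=0,\qquad J_{i+1}=J_i+J_{Z_iZ_{i+1}},\qquad\psi_i=(J_i,\mu_{Z_i}).$$

By 3.1a and 3.1c, $|\psi_{i+1}-\psi_i|\le4\varrho(Z_i,Z_{i+1})$. Put $y=R/(11\,m^{1/4})$. If no step is long, then $J_t$ is a flow from $Z_0$ to $Z_t$. In that case 3.1b gives

$$|Z_0-Z_t|\ge R\quad\Longrightarrow\quad|\psi_t-\psi_0|\ge2y.\tag{7}$$

Now form the following combinations in $\mathbb H$, with $i$ running over the odd numbers below $t$:

$$\bar\psi_i=\sum_wp_{Z_iw}\cdot(J_i+J_{Z_iw},\mu_w),\qquad S=\sum_i(\psi_{i+1}-\bar\psi_i),\qquad S'=\sum_i(\psi_{i-1}-\bar\psi_i).$$

Then $\psi_t-\psi_0=S-S'$.

The shift by $-J_t$ is an affine isometry. It carries $\psi_{t-i}$ and $\bar\psi_{t-i}$ to the points $\psi_i$ and $\bar\psi_i$ built from the reversed path $Z_t,\dots,Z_0$. Thus $|S'|$ equals the value of $|S|$ on the reversed path. By reversibility, $|S|$ and $|S'|$ have the same distribution.

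The terms of $S$ are martingale differences, and

$$|\psi_{i+1}-\bar\psi_i|\le\alpha_{i+1}:=4\varrho(Z_i,Z_{i+1})+4\,\mathbb E\big(\varrho(Z_i,Z_{i+1})\,\big|\,Z_i\big).$$

The variables $\alpha_i$ do not depend on $R$, and $\mathbb E\,\alpha_i^2\le64s^2$. By Lemma A.1, there is a function $T$, independent of $R$, such that

$$\mathbb P(|\psi_t-\psi_0|\ge2y)\le2\,\mathbb P(|S|\ge y)\le2T(y),\qquad\int_0^\infty y\,T(y)\,dy\le C\,t\,s^2.$$

A long step occurs with probability at most $ts^2/D^2$, and never if $D=\infty$. Therefore, by (7),

$$\begin{aligned}\mathbb E\,\varrho(Z_0,Z_t)^2&=\int_0^D2R\;\mathbb P(|Z_0-Z_t|\ge R)\,dR\\&\le ts^2+4\int_0^\infty R\;T\Big(\frac R{11\,m^{1/4}}\Big)\,dR\ \le\ C\sqrt m\;t\,s^2.\qquad∎\end{aligned}$$

## 5 Kirszbraun's theorem

The assumptions on the target below are the same as in [1, Theorem 5.1].

**5.1. Kirszbraun's theorem for Ricci curvature.** *Let $M$ be a complete connected $m$-dimensional Riemannian manifold with $\operatorname{Ric}\ge(m-1)\kappa$, and let $\mathcal U$ be a complete $\mathrm{CAT}(\kappa)$ space. Let $f\colon Q\to\mathcal U$ be a short map defined on a nonempty subset $Q\subset M$. If $\kappa>0$, assume that $f(Q)$ lies in a closed ball of radius $\pi/(2\sqrt\kappa)$.*

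*Then $f$ extends to a map $M\to\mathcal U$ with Lipschitz constant at most $C\,m^{1/4}$, where $C$ is an absolute constant.*

We first extend $f$ to a map $g$ that is short up to an additive error, and then remove the error. The next lemma does the second step. It will matter that its bound on $|F-g|$ does not involve $K$.

**5.2. Lemma.** *Let $(X,\varrho)$ have Markov type 2 with constant $K$, and let $\mathcal U$ be a Hadamard space. Suppose $g\colon X\to\mathcal U$ and $r\colon X\to[0,\infty)$ satisfy*

$$|g(x)-g(y)|\le\varrho(x,y)+r(x)+r(y).$$

*Then there is a $2K$-Lipschitz map $F\colon X\to\mathcal U$ with $|F(x)-g(x)|\le3r(x)$ for all $x$.*

*Proof.* Fix a finite set $S\subset X$. All sums below run over $S$.

**Claim.** *Let $w_{xy}=w_{yx}\ge0$, $w_{xx}=0$ and $\lambda_x>0$. Then some map $F\colon S\to\mathcal U$ satisfies*

$$\sum_{x,y}w_{xy}|F(x)-F(y)|^2+\sum_x\lambda_x|F(x)-g(x)|^2\le3K^2\sum_{x,y}w_{xy}\varrho(x,y)^2+6\sum_x\lambda_xr(x)^2.$$

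*Proof of the claim.* Let $F$ minimize the strongly convex function

$$\tfrac12\sum_{x,y}w_{xy}|F(x)-F(y)|^2+\sum_x\lambda_x|F(x)-g(x)|^2$$

on $\mathcal U^S$. The left side of the claim equals $\sum_x e(x)$, where

$$e(x)=\sum_yw_{xy}|F(x)-F(y)|^2+\lambda_x|F(x)-g(x)|^2.$$

Let $\Lambda=\operatorname{diag}(\lambda_x)$ and $(Au)(x)=\sum_yw_{xy}(u(x)-u(y))$. Set $G=(A+\Lambda)^{-1}$. For large $n$, the matrix $p=\mathrm{Id}-\frac1n\Lambda^{-1}A$ is stochastic and reversible with respect to $\lambda$. We have

$$G\Lambda=\sum_{t\ge0}\pi_t\,p^t,\qquad\pi_t=\frac{n^t}{(n+1)^{t+1}},\qquad\sum_t\pi_t=1,\qquad\sum_tt\,\pi_t=n.$$

In particular, $G$ is symmetric, its entries are nonnegative, and $\sum_x\lambda_xG_{xy}=1$. Applying Markov type to each $p^t$, we get

$$\sum_{x,y}\lambda_xG_{xy}\lambda_y\,\varrho(x,y)^2\le K^2n\sum_{x,y}\lambda_xp_{xy}\,\varrho(x,y)^2=K^2\sum_{x,y}w_{xy}\,\varrho(x,y)^2.\tag{8}$$

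Fix $z\in\mathcal U$ and set $u(x)=|z-F(x)|^2$. Each $F(x)$ is a minimizer when the other values of $F$ are fixed. So (1) gives

$$\big((A+\Lambda)u\big)(x)\le\lambda_x|z-g(x)|^2-e(x).$$

Applying $G$, we obtain

$$0\le u(x)\le\sum_yG_{xy}\big(\lambda_y|z-g(y)|^2-e(y)\big).$$

Put $z=g(x)$, multiply by $\lambda_x$ and sum over $x$. This gives

$$\sum_ye(y)\le\sum_{x,y}\lambda_xG_{xy}\lambda_y\,|g(x)-g(y)|^2.$$

Since $|g(x)-g(y)|^2\le3\big(\varrho(x,y)^2+r(x)^2+r(y)^2\big)$, the claim follows from (8). △

To each map $F\colon S\to\mathcal U$ assign the array of numbers $|F(x)-F(y)|^2$ and $|F(x)-g(x)|^2$. Let $\Omega$ be the closure of the set of arrays that dominate one of these coordinatewise. By convexity of the distance, $\Omega$ is convex.

The array with entries $3K^2\varrho(x,y)^2$ and $6r(x)^2$ belongs to $\Omega$. Otherwise a linear function with nonnegative coefficients would strictly separate it from $\Omega$. A small perturbation makes all coefficients positive, and this contradicts the claim.

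Thus, for any finite $S$ and any $\varepsilon>0$, some map on $S$ satisfies the required inequalities up to $\varepsilon$. Pass to the limit along an ultrafilter on the directed set of pairs $(S,\varepsilon)$. We get a map from $X$ to an ultrapower of $\mathcal U$ that satisfies the inequalities exactly. The ultrapower is $\mathrm{CAT}(0)$ and contains $\mathcal U$ as a complete convex subset. Composing with the projection to $\mathcal U$ gives $F$. ∎

**5.3. Smoothing theorem.** *Let $0<D\le\infty$ and $\operatorname{Ric}\ge-m/D^2$, and let $\mathcal U$ be a Hadamard space. Suppose $g\colon M\to\mathcal U$ and $r\colon M\to[0,\infty)$ satisfy*

$$r\le D\qquad\text{and}\qquad|g(x)-g(y)|\le|x-y|+r(x)+r(y).$$

*Then there is a $C\,m^{1/4}$-Lipschitz map $F\colon M\to\mathcal U$ with $|F(x)-g(x)|\le10\,r(x)$ for all $x$.*

*Proof.* If $D=\infty$, combine 4.1 and 5.2. Otherwise rescale both spaces so that $D=1$.

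Let $\mathring{\mathcal U}$ be the cone over $\frac16\cdot\mathcal U$. Let $\mathring g(x)\in\mathring{\mathcal U}$ be the point of norm $6$ in the direction $g(x)$. Then

$$|\mathring g(x)-\mathring g(y)|\le\min\{|x-y|,12\}+r(x)+r(y).$$

The metric $\min\{|x-y|,12\}$ is within a factor $12$ of $\min\{|x-y|,1\}$. So by 4.1 and 5.2, there is a $C\,m^{1/4}$-Lipschitz map $\mathring F\colon M\to\mathring{\mathcal U}$ with $|\mathring F-\mathring g|\le3r\le3$. In particular $|\mathring F|\ge3$.

Let $F(x)\in\mathcal U$ be the direction of $\mathring F(x)$. By (2), if $|v|,|w|\ge3$ and $|v-w|<6$, then the directions of $v$ and $w$ are at most $\pi|v-w|$ apart in $\mathcal U$. Hence $|F-g|\le3\pi r$, and $F$ is locally $C\,m^{1/4}$-Lipschitz. Since $M$ is geodesic, the same constant works globally. ∎

*Proof of 5.1.* After rescaling, $\kappa$ is $0$, $-1$ or $1$.

*Case $\kappa\le0$.* Extend $f$ to a short map $\bar f\colon M\to\operatorname{Inj}\mathcal U$. Let $r(x)$ be twice the distance from $\bar f(x)$ to $\mathcal U$. Choose $g(x)\in\mathcal U$ with $|g(x)-\bar f(x)|\le r(x)$. Then

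$$|g(x)-g(y)|\le|x-y|+r(x)+r(y),$$

and on $Q$ we have $r=0$ and $g=f$.

If $\kappa=0$, apply 5.3 with $D=\infty$. If $\kappa=-1$, then $r\le2\delta$, and we apply 5.3 with $D=1$ to the target $\frac1{2\delta}\cdot\mathcal U$ and the function $r/(2\delta)$. In both cases the resulting map agrees with $f$ on $Q$.

*Case $\kappa=1$.* Let $z$ be the center of the ball containing $f(Q)$. Regard $\mathcal U$ as the unit sphere in its cone. By the case $\kappa=0$, the map $f$ has an $L$-Lipschitz extension $\mathring F$ into the cone, with $L=C\,m^{1/4}$.

The cone over the closed ball of radius $\pi/2$ about $z$ is closed and convex, being a sublevel set of the Busemann function of the ray through $z$. After projecting, we may assume that $\mathring F$ takes values in it.

Set $t(x)=L\cdot\operatorname{dist}(x,Q)$, and let $v(x)$ be the midpoint of $\mathring F(x)$ and $t(x)\cdot z$. The map $v$ is $L$-Lipschitz. Since $|\mathring F|+t\ge1$ and the two points make an angle at most $\pi/2$,

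$$|v|^2\ge\tfrac14\big(|\mathring F|^2+t^2\big)\ge\tfrac18.$$

Let $F(x)$ be the direction of $v(x)$. Then $F=f$ on $Q$. By (2), $F$ is locally, and hence globally, $\pi\sqrt2\,L$-Lipschitz. ∎

## 6 The exponent is optimal

**6.1. Theorem.** *For each $m\ge2$ there are a complete $m$-dimensional manifold $M$ with $\operatorname{Ric}\ge0$, a finite set $Q\subset M$, and a short map from $Q$ to a Euclidean space, such that every extension of this map to $M$ has Lipschitz constant at least*

$$c\,\frac{m^{1/4}}{(\log m)^{9/4}}.$$

The manifold will be a product of rescaled copies of the following block.

**6.2. Lemma.** *For each integer $k\ge2$ there are a complete manifold $M_k$ with $\operatorname{Ric}>0$ and $\dim M_k\le C\,k^2\log^2k$, and a map $q\colon\mathbb Z^k\to M_k$, such that*

$$\tfrac18\cdot\#\{\,i:\theta_i\ne\theta_i'\,\}\ \le\ |q(\theta)-q(\theta')|\ \le\ C\sqrt{\log k}\cdot\|\theta-\theta'\|_1.$$

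In the construction, motion along the coordinate $\theta_i$ is expensive except in a small ball reserved for $i$. The negative curvature this creates is absorbed by a paraboloid of high dimension.

*Proof.* Set $n=\lceil\log_2k\rceil$ and $\Lambda=8\log k$, so that $n\le\Lambda$. Choose distinct points $c_1,\dots,c_k\in\{0,1\}^n\subset\mathbb R^n$. Fix a smooth radial function $\chi\colon\mathbb R^n\to[0,1]$ with $\chi(0)=1$, supported in the ball of radius $\frac14$, whose gradient and Hessian have norm at most $C$. Put

$$w_i(b)=\Lambda\,\big(1-\chi(b-c_i)\big).$$

Let $W$ be the graph of the function $\frac12|x|^2$ on $\mathbb R^N$, where $N\ge11$ will be chosen later. Set $\sigma=1+|x|^2$ and $\ell=\log\sigma$. The principal curvatures of $W$ are $\sigma^{-1/2}$, with multiplicity $N-1$, and $\sigma^{-3/2}$. The Hessian of $\sigma$ is $2\sigma^{-1/2}$ times the second fundamental form, and $|\nabla\sigma|\le2$. Hence

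$$\operatorname{Ric}_W\ge\frac{N-1}{\sigma^2},\qquad|\nabla\ell|\le\frac2\sigma,\qquad\|\operatorname{Hess}\ell\|\le\frac4{\sigma^2},\qquad\Delta\ell\ge\frac{2N-6}{\sigma^2}.\tag{9}$$

On $W\times\mathbb R^n\times\mathbb R^k$ consider the complete metric

$$g_W+e^{2v}|db|^2+\sum_{i=1}^ke^{2u_i}d\theta_i^2,\qquad v=-\ell-\log k,\qquad u_i=v+\sigma^{-4}w_i(b).\tag{10}$$

*Curvature.* Let $B=W\times\mathbb R^n$, with the metric given by the first two terms. The standard formulas for warped products show that its Ricci tensor has no mixed terms. It equals

- $\operatorname{Ric}_W-n(\operatorname{Hess}v+dv^2)$ along $W$;
- $\Delta\ell-n|\nabla\ell|^2$ on unit vectors along $\mathbb R^n$.

By (9), $\operatorname{Ric}_B\ge(N-1-Cn)/\sigma^2$.

The Ricci tensor of (10) has no mixed terms either. It equals

$$\operatorname{Ric}_B-\sum_i\big(\operatorname{Hess}_Bu_i+du_i^2\big)\qquad\text{and}\qquad-\Delta_Bu_i-\sum_j\langle\nabla u_i,\nabla u_j\rangle\tag{11}$$

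along $B$ and on the unit vector along $\theta_i$, respectively.

For a function $u$ on $B$ and vectors $X,Y$ tangent to $W$, we have

$$\begin{aligned}\operatorname{Hess}_Bu(X,Y)&=\operatorname{Hess}_Wu(X,Y),\\ \operatorname{Hess}_Bu(X,\partial_\alpha)&=X\partial_\alpha u-dv(X)\,\partial_\alpha u,\\ \operatorname{Hess}_Bu(\partial_\alpha,\partial_\beta)&=\partial_\alpha\partial_\beta u+\delta_{\alpha\beta}\,e^{2v}\langle\nabla v,\nabla_Wu\rangle,\end{aligned}$$

where $\partial_\alpha$ denotes differentiation in $b$. By (9),

$$|\nabla_Wu_i|\le C\Lambda/\sigma,\qquad\|\operatorname{Hess}_Wu_i\|\le C\Lambda/\sigma^2.$$

At any point, the $b$-derivatives of $u_i$ vanish for all indices except at most one. Since $e^{-v}=k\sigma$, for that index

$$e^{-v}|\partial u_i|\le\frac{Ck\Lambda}{\sigma^3},\qquad e^{-v}\|\nabla_W\partial u_i\|\le\frac{Ck\Lambda}{\sigma^4},\qquad e^{-2v}\|\partial^2u_i\|\le\frac{Ck^2\Lambda}{\sigma^2}.$$

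It follows that

$$\sum_i|\nabla u_i|\le\frac{Ck\Lambda}\sigma,\qquad\sum_i\|\operatorname{Hess}_Bu_i\|\le\frac{Ck^2\Lambda}{\sigma^2}.$$

Since $N\ge11$, we also have $\Delta_W\sigma^{-4}=\sigma^{-4}(16|\nabla\ell|^2-4\Delta\ell)\le0$. As $w_i\ge0$, this gives

$$\Delta_Bu_i\le\Delta_Wu_i+n\,\|\operatorname{Hess}_Bu_i\|\le-\Delta\ell+Ck^2\Lambda^2/\sigma^2.$$

Substituting into (11), we get

$$\operatorname{Ric}\ge(N-1-Ck^2\Lambda^2)/\sigma^2.$$

This is positive for some $N\le C\,k^2\log^2k$.

*Distances.* Let $M_k$ be the manifold (10) with all distances multiplied by $k$. Let $q(\theta)$ be the point with coordinates $x=0$, $b=0$ and $\theta$.

Over $x=0$ the metric of $M_k$ is $|db|^2+\sum e^{2w_i}d\theta_i^2$. To change $\theta_i$ by $1$, move $b$ to $c_i$, change $\theta_i$ there, and move $b$ back. This path has length at most $2\sqrt n+1$, which proves the upper bound.

Now suppose that $\theta$ and $\theta'$ differ in $s\ge1$ coordinates. Consider a curve of length $l$ from $q(\theta)$ to $q(\theta')$. We need $s\le8l$, so we may assume $l<k$. Then the curve stays in the region $\sigma\le2$, where the metric of $M_k$ is at least

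$$\tfrac14\Big(|db|^2+\sum_ie^{w_i/8}d\theta_i^2\Big).$$

In particular $l\ge\frac12$.

Suppose that $b$ visits exactly $j$ of the balls of radius $\frac14$ about the points $c_i$. These balls are at least $\frac12$ apart, so $l\ge(j-1)/4$. For each unvisited ball, $e^{w_i/8}=k$ along the whole curve. So if $j\le s$, then

$$l\ge\tfrac12\sqrt{k(s-j)}\ge\tfrac12(s-j).$$

In all cases, $s\le j+2l\le1+6l\le8l$. ∎

*Proof of 6.1.* Let $k$ be even. By Kashin's theorem [8], there are an absolute constant $0<a\le\frac12$ and a subspace $E\subset\mathbb R^k$ of dimension $k/2$ on which $\|y\|_1\ge2a\sqrt k\,|y|$. Coordinates of absolute value below $a|y|/\sqrt k$ contribute at most $a\sqrt k\,|y|$ to $\|y\|_1$. So by the Cauchy–Schwarz inequality,

$$\#\{\,i:|y_i|\ge a|y|/\sqrt k\,\}\ge a^2k\qquad\text{for all }y\in E.\tag{12}$$

Let $p$ be the smallest integer with $2^p\ge4\sqrt k/a$. Consider the Riemannian product

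$$M=M_k\times(2\cdot M_k)\times\dots\times(2^p\cdot M_k).$$

For $\tau\in[0,2^p]$ define $q_\tau\colon\mathbb R^k\to M$ by

$$q_\tau(y)=\Big(q\big(\lfloor2^{-j}(y+\tau\mathbf 1)\rfloor\big)\Big)_{j=0,\dots,p},$$

where $\mathbf 1=(1,\dots,1)$ and the integer part is taken coordinatewise.

Write $\mathbb E_\tau$ for the average over $\tau$. For real $t,t'$ and $j\le p$,

$$\mathbb E_\tau\big|\lfloor2^{-j}(t+\tau)\rfloor-\lfloor2^{-j}(t'+\tau)\rfloor\big|=2^{-j}|t-t'|.$$

Hence the upper bound in 6.2 gives

$$\mathbb E_\tau|q_\tau(y)-q_\tau(y')|\le C(\log k)^{3/2}\,\|y-y'\|_1.\tag{13}$$

Let $\mathbb B\subset E$ be the ball of radius $\rho=2^p\sqrt k\ge4k/a$ about the origin. Let $Y\subset\mathbb B$ be a maximal set with mutual distances at least $\sqrt k/a$.

For distinct $y,y'\in Y$, the number $t=a|y-y'|/\sqrt k$ lies in $[1,2^p]$. Choose $j$ with $2^j\le t<2^{j+1}$. By (12), the integer parts at level $j$ differ in at least $a^2k$ coordinates, whatever $\tau$ is. So the lower bound in 6.2 gives

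$$|q_\tau(y)-q_\tau(y')|\ge2^j\,a^2k/8\ge\beta\,|y-y'|,\qquad\text{where }\beta=a^3\sqrt k/16.$$

Thus $f_\tau\colon q_\tau(y)\mapsto\beta y$ is a well-defined short map from the finite set $q_\tau(Y)$ to $E$.

Suppose that every $f_\tau$ has an $L$-Lipschitz extension $F_\tau\colon M\to E$. The maps $f_\tau$ are piecewise constant in $\tau$, so we can choose $F_\tau$ to be piecewise constant too. Define

$$G\colon\mathbb R^k\to E,\qquad G(y)=\tfrac1\beta\,\mathbb E_\tau F_\tau(q_\tau(y)).$$

Then $G(y)=y$ on $Y$. By (13),

$$|G(y)-G(y')|\le\lambda\|y-y'\|_1,\qquad\text{where }\lambda=C\,L\,(\log k)^{3/2}/\sqrt k.$$

Assume that $\lambda\le\frac18$. Every $y\in\mathbb B$ is within Euclidean distance $\sqrt k/a$ of $Y$, and hence within $\ell_1$-distance $k/a$. Therefore

$$|G(y)-y|\le\lambda k/a+\sqrt k/a\le k/a\le\rho/4.$$

After mollifying $G$ on $\mathbb R^k$, we may assume that it is smooth, that $|\partial_iG|\le\lambda$ for all $i$, and that $|G(y)-y|\le\rho/2$ on $\mathbb B$.

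On the boundary of $\mathbb B$, the outward normal component of $G$ is at least $\rho/2$. By the divergence theorem in $E$, the average of $\operatorname{div}(G|_E)$ over $\mathbb B$ is at least $\frac12\dim E=k/4$. On the other hand, $G$ takes values in $E$, so

$$\operatorname{div}(G|_E)=\operatorname{trace}dG=\sum_i\langle\partial_iG,e_i\rangle\le k\lambda\le k/8,$$

a contradiction.

So $\lambda>\frac18$. It follows that for some $\tau$, every extension of $f_\tau$ has Lipschitz constant at least $c\sqrt k/(\log k)^{3/2}$.

Finally, $\dim M\le C\,k^2\log^3k$. Given a large $m$, choose an even $k$ of order $\sqrt m/(\log m)^{3/2}$ with $\dim M\le m$, and multiply $M$ by a Euclidean factor to reach dimension $m$. The remaining values of $m$ are covered by decreasing $c$. ∎

## 7 Comments and open problems

The exponent in Corollary 3.3 is also optimal. The set $q(\{0,1\}^k)\subset M_k$ has $\Phi\le Ck^2$. By a theorem of Ohta [19], $\mathrm{CBB}(0)$ spaces have Markov type 2 with an absolute constant. After $k$ steps, the simple random walk on the cube is at expected Hamming distance at least $k/3$ from its start. So by 6.2, any embedding of this set in a $\mathrm{CBB}(0)$ space has distortion at least $c\sqrt{k/\log k}$. In dimension $m$ this gives $c\,m^{1/4}/\log m$. For isometric embeddings of finite sets see [13], and for quotients of Hilbert space see [14].

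The bound $m^{1/4}$ does not follow from volume comparison alone. The divergence argument in the proof of 6.1 shows that the normed space $\ell_1^m$ requires a constant of order at least $\sqrt m$. In our proof, the Euclidean structure of the tangent spaces is what makes (5) a Hilbert metric.

Theorem 6.1 also gives optimality for each $\kappa<0$. One shrinks the example and regards a small Euclidean ball as a ball in hyperbolic space.

**7.1. Open problem.** *Is the optimal constant in Theorem 5.1 bounded below by $c\,m^{1/4}$, with no logarithmic factor?*

A manifold has nonnegative *$k$-th intermediate Ricci curvature* if $\sum_{i=1}^k\sec(e_0,e_i)\ge0$ for all orthonormal vectors $e_0,\dots,e_k$. The following question has a positive answer for $k=1$ by [12], and for $k=m-1$ by Theorem 5.1.

**7.2. Open problem.** *Under this condition, do short maps to Hadamard spaces extend with Lipschitz constant $C\,k^{1/4}$, independently of the dimension?*

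## A Dominated martingales

The following is a version of a lemma of Ding, Lee and Peres [6].

**A.1. Lemma.** *Let $\alpha_1,\dots,\alpha_n\ge0$ be random variables adapted to a filtration $(\mathcal F_i)$ on a finite probability space. There is a function $T\ge0$ with*

$$\int_0^\infty y\,T(y)\,dy\le C\sum_i\mathbb E\,\alpha_i^2$$

*that has the following property. For any Hilbert-space-valued martingale differences $\xi_i$ with $|\xi_i|\le\alpha_i$ and any $y>0$,*

$$\mathbb P\big(|\xi_1+\dots+\xi_n|\ge y\big)\le T(y).$$

*Proof.* Set $V_i=\sum_{j\le i}\mathbb E(\alpha_j^2\mid\mathcal F_{j-1})$ and $V=V_n$. Given $y$, write $\xi_i=\xi_i'+\xi_i''$, where

$$\xi_i'=\xi_i\mathbf 1_{\alpha_i\le y}-\mathbb E(\xi_i\mathbf 1_{\alpha_i\le y}\mid\mathcal F_{i-1}).$$

On the event $V\le y^2$, the sum $\sum\xi_i$ equals $S'+S''$, where

$$S'=\sum_i\mathbf 1_{V_i\le y^2}\,\xi_i',\qquad S''=\sum_i\xi_i''.$$

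We have $\mathbb E|S''|\le2\sum_i\mathbb E\,\alpha_i\mathbf 1_{\alpha_i>y}$. Since $V_i$ is $\mathcal F_{i-1}$-measurable, the terms $\eta_i$ of $S'$ are martingale differences. The Burkholder–Rosenthal inequality in Hilbert space [20] gives

$$\begin{aligned}\mathbb E|S'|^4&\le C\,\mathbb E\Big(\sum_i\mathbb E(|\eta_i|^2\mid\mathcal F_{i-1})\Big)^2+C\sum_i\mathbb E|\eta_i|^4\\&\le C\,\mathbb E\min\{V,y^2\}^2+C\sum_i\mathbb E\,\alpha_i^4\mathbf 1_{\alpha_i\le y}.\end{aligned}$$

By Markov's inequality, we can take

$$T(y)=\mathbb P(V>y^2)+\frac4y\sum_i\mathbb E\,\alpha_i\mathbf 1_{\alpha_i>y}+\frac C{y^4}\,\mathbb E\min\{V,y^2\}^2+\frac C{y^4}\sum_i\mathbb E\,\alpha_i^4\mathbf 1_{\alpha_i\le y}.$$

Integrated against $y\,dy$, each of the four terms gives a constant multiple of $\mathbb E\,V=\sum_i\mathbb E\,\alpha_i^2$. ∎
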